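\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{corol}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{subl}[prop]{Sublemma}
\theoremstyle{remark}
\newtheorem*{quest}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Ret}{\mathrm{Ret}}
\newcommand{\one}{\mathbf{1}}
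\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Osc}{Osc}

\begin{document}

\title[Ergodicity for Every Parameter]
{Ergodicity for Every Parameter: Smooth Deformations and Generic Families of Volume-Preserving Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed connected manifold of dimension $d\ge2$. We show that a $C^1$-generic volume-preserving diffeomorphism $h$ has the following property: $h\circ f$ is ergodic, and even weakly mixing, for \emph{every} volume-preserving diffeomorphism $f$ of class $C^r$ with $r>d/(d-1)$. This covers all $C^\infty$ maps, and all $C^2$ maps if $d\ge 3$. We also show that in a generic $C^1$ family with finitely many parameters, \emph{every} member is weakly mixing. Both results come from a random perturbation that works simultaneously for all maps in a set whose metric entropy, in the sense of Kolmogorov and Tikhomirov, has exponent less than $d-1$.
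\end{abstract}

\maketitle

\section{Introduction}

Whether a typical conservative system is ergodic depends on its regularity. Oxtoby and Ulam \cite{OU} showed that the answer is positive for homeomorphisms. For very smooth diffeomorphisms it is negative, because of KAM theory.

The $C^1$ case was settled in stages. Avila and Bochi \cite[Theorem~A]{AB} proved that for a generic volume-preserving diffeomorphism, the set of points without zero Lyapunov exponents is either null or an ergodic component in which almost every orbit is dense. Avila, Crovisier and Wilkinson \cite{ACW} showed that generically either all exponents vanish almost everywhere or the map is nonuniformly Anosov and weakly mixing. The second alternative has recently been strengthened to stable ergodicity \cite{SE}. Finally, Tang and Li \cite{TL} proved that ergodicity is generic, whatever the exponents.

These theorems describe one generic map at a time. In a generic family they give ergodicity for a residual set of parameters, and they leave open how large the set of exceptions is. Many generic properties, such as hyperbolicity of the periodic orbits, necessarily fail somewhere along certain paths. We show that ergodicity behaves differently: \emph{there are no exceptional parameters}, even in certain families of infinite dimension.

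\subsection{Generic Ergodicity without Exceptions}

Let $M$ be a closed connected smooth manifold of dimension $d\ge2$, with a smooth volume $m$ of total mass one. For real $r\ge1$, let $\Diff^r_m(M)$ be the group of $C^r$ diffeomorphisms preserving $m$.

\begin{thm}\label{t.main}
There is a residual set $\cR\subset\Diff^1_m(M)$ such that for every $h\in\cR$, every $r>d/(d-1)$ and every $f\in\Diff^r_m(M)$, the diffeomorphism $h\circ f$ is weakly mixing with respect to $m$.
\end{thm}

The residual set does not depend on $f$, and $f$ need not be close to the identity. By conjugation, $f_1\circ h\circ f_2$ is also weakly mixing for all $f_1$, $f_2$ as above. If $h\circ f$ is ergodic then its nonuniformly hyperbolic set has measure $0$ or $1$, and almost every orbit is dense. So the conclusion of \cite[Theorem~A]{AB} holds on the entire coset. The case $f=\id$ contains the theorem of Tang and Li.

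For a compact manifold $\cT$, possibly with boundary, let $\cF(\cT)$ be the space of $C^1$ maps $(t,x)\in\cT\times M\mapsto f_t(x)\in M$ such that each $f_t$ belongs to $\Diff^1_m(M)$. With the $C^1$ topology it is a Baire space.

\begin{thm}\label{t.family}
For a generic family in $\cF(\cT)$, the diffeomorphism $f_t$ is weakly mixing for every $t\in\cT$.
\end{thm}

In this sense the non-ergodic diffeomorphisms have infinite codimension.

\subsection{Perturbing Many Maps at Once}

Call a set $\cK$ of $m$-preserving homeomorphisms \emph{thin} if there are $K\ge1$ and $\beta\in(0,d-1)$ such that:
\begin{itemize}
\item $f$ and $f^{-1}$ are $K$-Lipschitz for every $f\in\cK$;
\item for every $\eps\in(0,1)$, the set $\cK$ is covered by at most $\exp(K\eps^{-\beta})$ balls of radius $\eps$ in the uniform metric.
\end{itemize}
Both theorems follow from the next one.

\begin{thm}\label{t.random}
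Let $\cK$ be thin. There are integers $T_n\to\infty$ and random diffeomorphisms $h_n\in\Diff^\infty_m(M)$, surely at $C^1$ distance $O(1/n)$ from the identity, such that for all continuous functions $\phi,\psi$,
$$
\sup_{f\in\cK}\left|\int\phi\cdot\psi\circ(h_n\circ f)^{T_n}\,dm-\int\phi\,dm\int\psi\,dm\right|\longrightarrow0
\quad\text{in probability.}
$$
\end{thm}

\subsection{Main Ideas of the Proof}

The perturbation is a product of independent small translations at many scales. If those below a certain scale are drawn anew at each iteration, the dynamics becomes a Markov chain. This scheme is due to Tang and Li \cite{TL}. We also take from them the plan of estimating close returns, bounding transition densities in $L^2$ through the motion of two points, and applying a Poincar\'e inequality at an intermediate scale. Their argument treats one map $f$ and estimates expectations. To treat a thin set we need failure probabilities that beat its covering numbers. We obtain them in three steps, and no result of \cite{AB,ACW,TL} is used.

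First, we estimate close returns and the two-point motion \emph{conditionally on the parameters met by many other paths}. This controls high moments. It shows that, with overwhelming probability, a short iterate of the transition operator has a moderate Hilbert--Schmidt norm.

Second, such a bound means that almost invariant functions can be described by few bits, independently of a sparse set of the translations of a given size~$s$. A hypersurface meets about $s^{-(d-1)}$ of these translations, and a function with a shorter description cannot be adapted to all of them. This is where the exponent $d-1$ appears. We deduce that the chain mixes in a time which is a small power of the inverse size of the noise.

Third, we remove the noise one scale at a time, by a chaining argument. At each stage the remaining noise hides the fine details of $f$, so that a union bound is possible in spite of the sensitivity to initial conditions.

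\subsection{Questions}

Theorem~\ref{t.main} is false for $r=1$, as $f=h^{-1}$ shows. The optimal statement would therefore be a positive answer to the following question, which we have not been able to settle.

\begin{quest}
Does Theorem~\ref{t.main} hold for all $r>1$?
\end{quest}

Our threshold tends to $1$ with the dimension, but on surfaces it just misses $r=2$. The inequality $\beta<d-1$ is needed in an essential way only in Proposition~\ref{p.mixing}. Note also that we assert nothing about Lyapunov exponents or dominated splittings of the maps in Theorems~\ref{t.main} and~\ref{t.family}.

\subsection{Organization of the Paper}

Section~\ref{s.prelim} defines the perturbation and collects its elementary properties. Sections~\ref{s.paths} and~\ref{s.scales} carry out the first two steps. Section~\ref{s.proof} contains the third step and the proofs of the theorems.

\section{Preliminaries on Random Perturbations}\label{s.prelim}

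Fix a Riemannian metric and a thin set $\cK$, with constants $K$ and $\beta$. Choose $b,\gamma,\alpha>0$ such that
\begin{equation}\label{e.exponents}
\beta(1+\gamma)<b,\qquad b(1+\gamma)<d-1,\qquad \alpha\le\min\big(\gamma/4,\ 1/(13d)\big).
\end{equation}
The letters $C,c$ denote positive constants that depend only on these data and on $M$. The integer $n$ is always large, and we put
$$
\tau=n^{-2},\qquad s_i=2^{-i}.
$$

\subsection{Cells and Layers}\label{ss.layers}

Take a finite atlas of charts in which $m$ is Lebesgue measure. Since $d\ge2$, a constant vector field on a ball of $\R^d$ extends to a compactly supported divergence-free field. Rescaling such fields, we find constants $i_0$, $C_0$ and, for each $i\ge i_0$, a finite set of \emph{cells} of scale $s=s_i$, called \emph{layer $i$}, with the following properties.
\begin{itemize}
\item Each cell $a$ has a center $o_a$. The centers are $s$-separated, and the closed balls $B(o_a,s)$ cover $M$.
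\item Each cell has a chart, a compact \emph{support} $V_a\supset B(o_a,4s)$ of diameter at most $C_0s$, and smooth divergence-free fields $\xi_{a,1},\dots,\xi_{a,d}$ supported in $V_a$. They satisfy $|\xi_{a,l}|\le C_0s$, $|\nabla\xi_{a,l}|\le C_0$, and $\xi_{a,l}=s\,\partial_l$ on $B(o_a,4s)$.
\item The layer is divided into at most $C_0$ \emph{classes}. Within a class the supports are pairwise disjoint.
\end{itemize}
For a \emph{parameter} $\theta\in[-\tau,\tau]^d$, let $h_{a,\theta}$ be the composition of the time-$\theta_l$ maps of the fields $\xi_{a,l}$, $l=1,\dots,d$. It preserves $m$ and $V_a$, it is the identity if $\theta=0$, and in the chart of $a$,
\begin{equation}\label{e.translation}
h_{a,\theta}^{\pm1}(y)=y\pm s\theta\qquad\text{for } y\in B(o_a,3s).
\end{equation}
Parameters are always drawn independently and uniformly. For a class $\cC$, we write $h_{\cC,\theta}$ for the product of the maps of its cells, where $\theta=(\theta_a)_{a\in\cC}$.

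Let $n_0=n$ and $n_{l+1}=\lceil(1+\gamma)n_l\rceil$, and let $\ell$ be the first index with $n_\ell\ge2^n$. We use the layers with index in
$$
I=\{i_0,i_0+1,\dots,n\}\cup\{n_1,\dots,n_\ell\}.
$$
The random diffeomorphism $h=h_n$ is the composition of all their maps, class by class, \emph{the coarsest layer acting first}. For $q\in I$, let $G_q$ be the composition of the layers of index less than $q$.

Since $|I|\le Cn$, every composition of consecutive factors of $h$ is at $C^1$ distance at most $Cn\tau=C/n$ from the identity. In particular it is $2$-bi-Lipschitz. If its factors have scale at most $s$, it moves points by at most $C\tau s$. We put $K_1=2K$ and $\Lambda=K_1C_0$.

\subsection{Oscillation}

For a bounded measurable function $w$ and a small $\rho>0$, let
$$
\Osc_\rho(w)=\rho^{-d}\iint_{\dist(x,y)<\rho}|w(x)-w(y)|\,dm(x)\,dm(y).
$$

\begin{lemma}\label{l.osc}
Let $F$, $F'$, $F_\cC$ denote $m$-preserving homeomorphisms.
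\begin{enumerate}
\item[(a)] For each constant $A>0$ we have $\Osc_{A\rho}(w)\le C_A\Osc_\rho(w)$. Hence $\Osc_\rho(w\circ F)\le C\Osc_\rho(w)$ if $F$ is $K_1$-bi-Lipschitz.
\item[(b)] If $\sup\dist(F,F')\le\rho$ then $\|w\circ F-w\circ F'\|_1\le C\Osc_\rho(w)$.
\item[(c)] $\|w-\int w\,dm\|_1\le C\rho^{-1}\Osc_\rho(w)$.
\item[(d)] For each class $\cC$ of scale $s$, let $F_\cC$ be $2$-bi-Lipschitz and move points by at most $s$. Then, with $\theta,\theta'$ independent,
$$
\Osc_{\tau s}(w)\le C\sum_{\cC}\E\,\|w\circ F_\cC\circ h_{\cC,\theta}-w\circ F_\cC\circ h_{\cC,\theta'}\|_1 .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear for $A\le1$. If $\dist(x,y)<3\rho/2$, the points within $\rho$ of both $x$ and $y$ form a set of measure at least $c\rho^d$. Averaging the triangle inequality over this set gives the case $A=3/2$, and we iterate.

For (b), average $|w(Fx)-w(z)|+|w(z)-w(F'x)|$ over $z\in B(Fx,\rho)$ and use (a).

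For (c), mollify $w$ at scale $\rho$. The result $w_\rho$ satisfies $\|w-w_\rho\|_1+\rho\|\nabla w_\rho\|_1\le C\Osc_\rho(w)$. Apply the $L^1$ Poincar\'e inequality on the connected manifold $M$.

For (d), let $a\in\cC$. By \eqref{e.translation}, the image of $m$ under $y\mapsto(h_{\cC,\theta}y,h_{\cC,\theta'}y)$, averaged over $\theta,\theta'$, has density at least $c(\tau s)^{-d}$ on the pairs $(x,x')$ with $x\in B(o_a,2s)$ and $\dist(x,x')\le c\tau s$. The images of these pairs under $F_\cC$ include all $(z,z')$ with $z\in B(o_a,s)$ and $\dist(z,z')\le c\tau s/2$. Sum over the cells and use (a).
\end{proof}

\subsection{Paths}\label{ss.paths}

Fix $f\in\cK$ and $q\in I$. The layers of index less than $q$ will be called \emph{quenched}, and the others form the \emph{noise}. A \emph{path of level $q$} is a sequence
$$
X_{t+1}=\Xi_t\circ G_q\circ f(X_t),
$$
where $\Xi_t$ is the composition of the noise layers, with parameters drawn anew at each step $t$. Given the quenched parameters, this is a Markov chain that preserves $m$. We write $P_{f,q}$ for its transition operator, and $\PP_{f,q}$, $\E_{f,q}$ for probability and expectation when $X_0$ has law $m$. These objects are functions of the quenched parameters.

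A step \emph{uses} a cell $a$ if the point to which the map of $a$ is applied lies in $V_a$. The copies of a noise cell at different steps count as different cells. The map that precedes a quenched cell is $K_1$-bi-Lipschitz and is the same at all steps. Therefore:
\begin{equation}\label{e.use}
\begin{gathered}
\text{if steps starting at $x$ and at $x'$ use the same}\\
\text{quenched cell of scale $s$, then $\dist(x,x')\le\Lambda s$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{l.noise}
Consider paths of level $q$.
\begin{enumerate}
\item[(a)] Given the quenched parameters and $X_0=x$, the point $X_1$ has density at most $(2\tau s_q)^{-d}$, supported in $B(G_qf(x),s_q/2)$.
\item[(b)] The laws of $(X_0,\dots,X_T)$ under $\PP_{f,q}$ and $\PP_{f',q}$ differ in total variation by at most $CT\sup\dist(f,f')/(\tau s_q)$.
\item[(c)] Consider a path for which the parameters of some set of cells are drawn once, and another for which they are redrawn at each step. The two can be coupled so as to coincide until the first is about to use one of these cells for the second time.
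\end{enumerate}
\end{lemma}

\begin{proof}
Take a cell of layer $q$ whose center is within $s_q$ of $G_qf(x)$, and fix the other parameters. By \eqref{e.translation}, the point is uniformly distributed in a cube of side $2\tau s_q$ just after this cell acts. The later maps preserve $m$, which gives (a). Replacing $f$ by a nearby $f'$ translates the cube by at most $C\sup\dist(f,f')$, which gives (b). For (c), draw each parameter when it is first used, and share that value between the paths.
\end{proof}

We will often reveal the parameter of a quenched cell only when a path uses it. After finitely many steps, of one or several paths, the revealed cells are called \emph{frozen}. Let $Z$ be the set of starting points of these steps. Conditionally on what has been revealed, the other parameters are still independent and uniform. Whatever their values, each frozen cell is used by the step starting at some point of $Z$. We write $\PP_Z$ for the conditional law of the remaining parameters, together with new noise and a new point $X_0$ of law $m$.

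The next lemma says that a cell which is used only once spreads the end of the path.

\begin{lemma}\label{l.fresh}
Let $0\le u<t$, and let $a$ be a cell of scale $s$ that is not frozen. Let $Y$ and $Y'$ be the positions just before and just after $a$ acts at step $u$. Let $\cO$ be the event that no other step among $0,\dots,t-1$ uses $a$.
\begin{enumerate}
\item[(a)] Suppose that $X_0$ is independent of the unrevealed parameters. Let the event $F\subset\{Y\in B(o_a,2s)\}$ and the point $z$ be determined by the path up to $Y$. Then
$$
\PP\big(F\cap\cO\cap\{\dist(X_t,z)\le\rho\}\big)\le C(\rho/\tau s)^d\,\PP(F).
$$
\item[(b)] Suppose moreover that $X_0$ has law $m$. If $F\subset\{Y'\in B(o_a,2s)\}$ is determined by the path from $Y'$ to $X_t$, the same inequality holds with $z=X_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on everything except the parameter $\theta_a$. The event that $F$ holds and $a$ is not used before step $u$ does not depend on $\theta_a$. On this event neither do $Y$ and $z$, and $Y'$ is uniform in a cube of side $2\tau s$. If $a$ is not used again, then $X_t$ is the image of $Y'$ under the $m$-preserving map obtained by setting $\theta_a=0$. This proves (a).

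In (b), the point $Y'$ has law $m$ and is independent of all the parameters. So we may generate the path from $Y'$ and argue in the same way backwards in time.
\end{proof}

At each step, every layer has a cell with both $Y$ and $Y'$ in $B(o_a,2s)$. It has at most $C$ cells with $Y$ or $Y'$ in that ball. We can therefore sum the bounds of Lemma~\ref{l.fresh} over a layer at the cost of a constant factor.

\section{Recurrence and Separation of Paths}\label{s.paths}

In this section $q\le n$ and $v=s_q$. We let
$$
N=n^{C_1},\qquad N'=dn(N+2),
$$
where the integer constant $C_1$ is chosen in Sublemma~\ref{sl.tube}.

\subsection{Close Returns}

\begin{lemma}\label{l.return}
For $1\le t\le N'$ and $\rho>0$,
$$
\PP_Z\big(\dist(X_0,X_t)\le\rho\big)\le(1+|Z|)\,e^{C\log^2n}\,\rho^d .
$$
\end{lemma}

\begin{proof}
Let $Q_t$ be the supremum of $\rho^{-d}\PP_Z(\dist(X_0,X_{t'})\le\rho)$ over $\rho>0$ and $1\le t'\le t$, and let $Q_0=0$. Put $u=\lfloor(t-1)/2\rfloor$. For $i_0<i\le q$ define
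\begin{align*}
E_i^-&=\big\{\dist\big(X_u,\,Z\cup\{X_0,\dots,X_{u-1}\}\big)\le2\Lambda s_i\big\},\\
E_i^+&=\big\{\dist\big(X_{u+1},\,\{X_{u+2},\dots,X_t\}\big)\le3K_1\Lambda s_i\big\}.
\end{align*}
Let $E_{i_0}^\pm$ be the sure event. The path is stationary and the time lags involved are at most $t/2$, so
$$
\PP_Z(E_i^\pm)\le C\big(1+|Z|+tQ_{\lfloor t/2\rfloor}\big)s_i^d .
$$

Let $\sigma$ be the distance from $X_u$ to $Z\cup\{X_{u'}:0\le u'<t,\ u'\ne u\}$. Let $i\in[i_0,q]$ be the least index with $\Lambda s_i<\sigma$, or $i=q$ if there is none. A cell of layer $i$ used at step $u$ is neither frozen nor used at another step. This follows from \eqref{e.use} if $i<q$, and holds for noise cells by definition. If $i>i_0$ then $\sigma\le2\Lambda s_i$, so $E_i^-$ or $E_i^+$ occurs.

Apply Lemma~\ref{l.fresh}(a) with $E_i^-$ and Lemma~\ref{l.fresh}(b) with $E_i^+$, and sum over the cells and over $i$. We get
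$$
Q_t\le Cn\tau^{-d}\big(1+|Z|+tQ_{\lfloor t/2\rfloor}\big).
$$
By induction $Q_t\le(1+|Z|)(n^Ct)^{1+\log_2t}$, and $t\le N'\le n^C$.
\end{proof}

\subsection{Two Paths}

Let $X$ and $X'$ be paths with the same starting point, the same quenched parameters, and independent noises.

\begin{lemma}\label{l.two}
$\PP_Z\big(\dist(X_N,X'_N)\le K_1v\big)\le(1+|Z|)\,e^{C\log^2n}\,v^d$.
\end{lemma}

\begin{proof}
Fix a small constant $\sigma_0$ and a large constant $A$. Let $\sigma$ be the minimum of $\sigma_0$, of the mutual distances of $X_0,\dots,X_{N-1}$, and of their distances to $Z$. Define $\sigma'$ likewise from $X'$. By symmetry, and at the cost of a factor $2$, we may restrict to the event $\sigma'\ge\sigma$. By Lemma~\ref{l.return},
\begin{equation}\label{e.sigma}
\PP_Z(\sigma\le\rho)\le(1+|Z|)\,e^{C\log^2n}\rho^d\qquad\text{for all }\rho>0 .
\end{equation}
This takes care of the event $\sigma\le A\Lambda v$.

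Now reveal the path $X$, freezing the cells it uses, and suppose that
$$
R:=\sigma/A>\Lambda v .
$$
Let $s\ge v$ be the largest dyadic number less than $R/\Lambda$. Suppose that $\dist(X_t,X_t')>R$ for some $t<N$, and take the first such $t$. Then $\dist(X_t,X'_t)\le2K_1R$. If $\sigma'\ge\sigma$, it follows that $X'_t$ is at distance more than $R$ from $Z$, from all of $X_0,\dots,X_{N-1}$, and from the other points $X'_u$ with $u<N$. By \eqref{e.use}, a cell of scale $s$ used by $X'$ at step $t$ is neither frozen nor used at another step.

Apply Lemma~\ref{l.fresh}(a) to $X'$, with $z=X_N$, and sum over the cells and the first exit time $t$. The conditional probability that such a $t$ exists, that $\sigma'\ge\sigma$, and that $\dist(X_N,X'_N)\le K_1v$ is at most $C\tau^{-d}(v/\sigma)^d$. Summing over the at most $n$ dyadic ranges of $\sigma$ with the help of \eqref{e.sigma} gives a bound of the required form. The remaining event is covered by the sublemma below.
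\end{proof}

\begin{subl}\label{sl.tube}
Suppose that $X$ has been revealed and $R>\Lambda v$. If $C_1$ is large enough, the conditional probability that $\dist(X_t,X'_t)\le R$ for all $t<N$ is at most $v^d$.
\end{subl}

\begin{proof}
Condition also on all parameters of scale larger than $R$. Call a cell \emph{fixed} if it is frozen or has scale larger than $R$, and \emph{free} otherwise. The noise cells of $X'$ are free. On the event in question no free cell is used twice, since \eqref{e.use} would give $\sigma\le(\Lambda+2)R$. By Lemma~\ref{l.noise}(c), we may assume that the free parameters are redrawn at each step.

Let $\phi$ be a density supported in $B(X_t,R)$, where $t\le N-2$, and let $\psi$ be its image after one step. We claim that
\begin{equation}\label{e.hardy}
\|\psi\|_2^2\le n^C\cD,\qquad\text{where }\cD=\|\phi\|_2^2-\|\psi\|_2^2
\end{equation}
and $C$ does not depend on $C_1$. Granting this, each step divides the squared $L^2$ norm of the surviving density by at least $1+n^{-C}$. After the first step this squared norm is at most $(2\tau v)^{-d}$, and $v\ge2^{-n}$. So the sublemma holds for large $C_1$.

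\smallskip
\emph{Location of the fixed cells.}
Put $o=X_{t+1}$. The density $\psi$ is supported in $B(o,2K_1R)$. A fixed cell of scale $s\le R$ is used by the step from some $z\in Z\cup\{X_0,\dots,X_{N-1}\}$. If $z=X_t$, its support lies in $B(o,(C_0+1)s)$, because the later maps have scale at most $s$. Otherwise $\dist(z,X_t)\ge AR$, and its support misses $B(o,5K_1R)$ provided $A$ is large. Define
$$
\Omega_v=B(o,5K_1R),\qquad \Omega_s=\Omega_v\smallsetminus B(o,(C_0+1)s)\quad\text{for } v<s\le R .
$$
Then no fixed cell of scale at most $s$ meets $\Omega_s$.

\smallskip
\emph{Almost invariance of $\psi$.}
After $f$, the step consists of at most $Cn$ operations, one for each class and each direction $l$. On the support of a fixed cell an operation is unitary. On the support of a free cell it is the average $\bar U$, over $|\theta|\le\tau$, of a one-parameter unitary group $U^\theta$. For $\lambda\in\R$ and $|\theta|\le\tau$ we have
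$$
|e^{i\theta\lambda}-1|^2\le\min(4,\tau^2\lambda^2)\le C\Big(1-\Big(\frac{\sin\tau\lambda}{\tau\lambda}\Big)^2\Big).
$$
By the spectral theorem, both $\|U^\theta\chi-\chi\|^2$ and $\|\bar U\chi-\chi\|^2$ are at most $C(\|\chi\|^2-\|\bar U\chi\|^2)$, the norms being those of $L^2(V_a)$. The losses $\|\chi\|^2-\|\bar U\chi\|^2$ of all cells and operations add up to $\cD$.

Consequently, every density $\chi$ that occurs from the start of the layer of scale $s$ onwards satisfies $\|\chi-\psi\|_{L^2(\Omega_s)}\le Cn\sqrt\cD$. If $a$ has scale $s$ and $V_a\subset\Omega_s$, then $a$ is free, and we obtain
$$
\|\psi\circ h_{a,\theta}-\psi\|_2\le Cn\sqrt\cD\qquad\text{for all }\theta\in[-\tau,\tau]^d.
$$
Let $B$ be a ball of radius $c\tau s$ centered in $B(o_a,s)$, and let $\psi_B$ be the mean of $\psi$ on $B$. Integrating over $\theta$ and using \eqref{e.translation},
\begin{equation}\label{e.ball}
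\int_B|\psi-\psi_B|^2\,dm\le Cn^2\cD .
\end{equation}

\smallskip
\emph{Chains of balls.}
Take a large constant $A'$. For $y\in B(o,3K_1R)$, let $s(y)$ be the largest dyadic number not exceeding $\max(v,\dist(y,o)/A')$. A cell of scale $s(y)$ with center within $s(y)$ of $y$ is supported in $\Omega_{s(y)}$. So \eqref{e.ball} holds for $B_y=B(y,c\tau s(y))$.

Follow the radial geodesic from $y$ away from $o$, up to distance $3K_1R$. We get a chain of at most $Cn/\tau$ such balls. Their radii do not decrease, consecutive balls overlap in a definite proportion of their volumes, and $\psi$ vanishes on the last one. By \eqref{e.ball}, consecutive means differ by at most $Cn\sqrt{\cD/m(B_y)}$. Hence $\int_{B_y}\psi^2\,dm\le n^C\cD$. Finally, $Cn\tau^{-d}$ of the balls $B_y$ cover the support of $\psi$. This proves \eqref{e.hardy}.
\end{proof}

\subsection{Simultaneous Estimates}

Put
$$
p_0=\lfloor\alpha n\rfloor,\qquad L_q=s_q^{-b}.
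$$
For $p_0\le q\le n$, choose an $s_q^{1+\gamma}$-dense subset $\cK_q\subset\cK$ with $\log|\cK_q|\le Cs_q^{-\beta(1+\gamma)}$. We say that an event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$.

\begin{prop}\label{p.uniform}
With high probability, for all $p_0\le q\le n$ and all $f\in\cK_q$,
\begin{gather}
\PP_{f,q}\big(\dist(X_0,X_t)\le\Lambda s_i\big)\le L_q\,s_i^d\qquad(1\le t\le N',\ i_0\le i\le q),\label{e.R}\\
\|P_{f,q}^{N+1}\|_{\HS}^2\le L_q .\label{e.HS}
\end{gather}
\end{prop}

\begin{proof}
Let $\pi_t(x,y)$ be the transition density after $t$ steps. By Lemma~\ref{l.noise}(a),
\begin{align*}
\|P_{f,q}^{N+1}\|_{\HS}^2&=\E_{f,q}\int\pi_1(X_N,y)\,\pi_1(X'_N,y)\,dm(y)\\
&\le(2\tau v)^{-d}\,\PP_{f,q}\big(\dist(X_N,X_N')\le K_1v\big).
\end{align*}
Let $W$ be the last probability, with $\rho=v$, or the probability in \eqref{e.R}, with $\rho=s_i$. Put $j=\lceil ns_q^{-\beta(1+\gamma)}\rceil$. Then $\E W^j$ is the probability that the event occurs for $j$ independent samples with the same quenched parameters. Reveal these samples one after another. At each stage $|Z|\le2jN'$, so Lemmas~\ref{l.return} and~\ref{l.two} give
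$$
\E W^j\le\big(j\,e^{C\log^2n}\rho^d\big)^j .
$$
By Markov's inequality, $W\le j\,e^{1+C\log^2n}\rho^d$ outside an event of probability $e^{-j}$. This survives the union over $q$, $f$, $t$ and $i$. Since $b>\beta(1+\gamma)$ and $q\ge p_0$, we have $j\,e^{1+C\log^2n}\tau^{-d}\le L_q$.
\end{proof}

\section{From Fine Scales to Coarse Scales}\label{s.scales}

\subsection{Regularity of Almost Invariant Functions}

The trivial comparison between oscillations at scales $s_p>s_q$ loses a factor $s_p/s_q$. For almost invariant functions we now reduce the loss to a power of $n$, up to an additive error.

\begin{prop}\label{p.test}
With high probability the following holds for all $p_0\le p<q\le n$, all $f\in\cK$, and all measurable functions $w_t:M\to[-1,1]$, $|t|\le N'$:
\begin{multline*}
\Osc_{\tau s_p}(w_0)\le n^C\Big(s_p^d\,L_q+\max_{|t|\le N'}\Osc_{\tau s_q}(w_t)\\
+\max_{-N'\le t<N'}\|w_{t+1}\circ h\circ f-w_t\|_1\Big).
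\end{multline*}
\end{prop}

\begin{proof}
For $f\in\cK_q$, let $(X_t)_{t\in\mathbb Z}$ be the stationary path of level $q$, and put
$$
e=\sum_{t=-N'}^{N'-1}\E_{f,q}\,|w_{t+1}(X_{t+1})-w_t(X_t)| .
$$
We will prove that, with high probability and for all such $f$,
\begin{equation}\label{e.goal}
\Osc_{\tau s_p}(w_0)\le n^C(s_p^dL_q+e).
\end{equation}
This is enough. Indeed, if $f'\in\cK$ is within $s_q^{1+\gamma}$ of $f$, then each step of the path is uniformly within $C\tau s_q$ of $h\circ f'$. By Lemma~\ref{l.osc}(a,b), $e$ is then at most $CN'$ times the sum of the two maxima in the statement for $f'$.

Write $s=s_p$ and $L=L_q$, and fix a class $\cC$ of layer $p$. Let $h_\cC$ be the map of this class with its actual parameters, and let $g$ be $f$ followed by all the factors that precede $h_\cC$. Put $Y_t=g(X_t)$ and $Y'_t=h_\cC(Y_t)$. For $S\subset\cC$ let $V_S=\bigcup_{a\in S}V_a$.

\smallskip
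\emph{Step 1: killed chains have small range.}
Define
\begin{align*}
(k_+\phi)(y)&=\E_{f,q}\big[\phi(Y'_1)\one_{\{Y_1\notin V_S\}}\bigm|Y'_0=y\big],\\
(k_-\phi)(y)&=\E_{f,q}\big[\phi(Y_{-1})\one_{\{Y_{-1}\notin V_S\}}\bigm|Y_0=y\big].
\end{align*}
These are contractions of $L^2$, and \emph{they do not depend on the parameters of the cells in $S$}. Neither do the survival probabilities $\rho_\pm=k_\pm^{N'}1$, the sets
$$
\mathcal B_\pm=\{k_\pm^{N'}\phi:\ |\phi|\le1\},
$$
or the event $\mathcal G_S$ that $\|k_\pm^{N+2}\|_{\HS}^2\le L$ for both signs.

The kernel of $k_\pm^{N+2}$ is at most that of the unkilled chain. The latter is the product of $P_{f,q}^{N+1}$, or its adjoint, with $L^2$ contractions. Thus \eqref{e.HS} implies $\mathcal G_S$ for every $S$.

On $\mathcal G_S$, the operator $k_\pm^{N+2}$ is the sum of an operator of rank at most $4L$ and an operator of norm at most $1/2$. Taking the $dn$-th power, we see that $k_\pm^{N'}$ is within $2^{-dn}\le s^d$ of an operator of rank at most $4dnL$. So $\mathcal B_\pm$ contains a subset of cardinality at most $\exp(Cn^2L)$ that is $Cs^d$-dense in the $L^2$ norm.

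\smallskip
\emph{Step 2: comparing the actual translations with independent ones.}
For $F_\pm\in\mathcal B_\pm$ and any parameters $\theta=(\theta_a)_{a\in\cC}$, let
$$
\Gamma_S(F_-,F_+;\theta)=\int_{V_S}\big|F_-\cdot(\rho_+\circ h_{\cC,\theta})-\rho_-\cdot(F_+\circ h_{\cC,\theta})\big|\,dm .
$$
Write $\Gamma_S$ for its value at the actual parameters, and $\bar\Gamma_S$ for its mean over $\theta$. Let $\Delta_S=\sup_{F_\pm}(\bar\Gamma_S-2\Gamma_S)\ge0$ on $\mathcal G_S$, and $\Delta_S=0$ elsewhere.

Condition on all parameters outside $S$. For fixed $F_\pm$, the variable $\Gamma_S$ is a sum of independent terms, one for each cell of $S$, with values in $[0,z]$, where $z=Cs^d$. Since $e^{-x}\le1-x/2$ on $[0,1]$,
$$
\E\exp\big((\bar\Gamma_S-2\Gamma_S)/2z\big)\le1 .
$$
Also $\Gamma_S$ and $\bar\Gamma_S$ are $1$-Lipschitz in each of $F_\pm\in L^1$. Summing over the finite sets of Step~1, we get $\E\exp(\Delta_S/2z)\le\exp(Cn^2L)$.

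Now choose $S$ at random, including each cell of $\cC$ independently with probability $\kappa=1/(4N')$. Write $\E_S$ for the average over this choice. The inequalities of Jensen and Markov show that
\begin{equation}\label{e.Delta}
\E_S\Delta_S\le Cn^2Ls^d
\end{equation}
outside an event of probability $e^{-L}$. Hence, with high probability, \eqref{e.Delta} holds for all $p$, $q$, $\cC$ and $f\in\cK_q$. From now on we assume \eqref{e.R}, \eqref{e.HS} and \eqref{e.Delta}.

\smallskip
\emph{Step 3: application to the functions $w_t$.}
Let $u_-=w_0\circ g^{-1}$ and $u_+=u_-\circ h_\cC^{-1}$, so that $u_-(Y_0)=u_+(Y_0')=w_0(X_0)$. Take
$$
F_-=k_-^{N'}(w_{-N'}\circ g^{-1}),\qquad F_+=k_+^{N'}(w_{N'}\circ g^{-1}\circ h_\cC^{-1}).
$$
The difference $F_\pm-\rho_\pm u_\pm$ is a conditional expectation of $w_{\pm N'}(X_{\pm N'})-w_0(X_0)$ times the indicator of survival. So its $L^1$ norm is at most $e$. Therefore, for every $\theta$, the number $\Gamma_S(F_-,F_+;\theta)$ is within $2e$ of
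$$
J_S(\theta)=\int_{V_S}\rho_-\cdot(\rho_+\circ h_{\cC,\theta})\cdot|u_--u_+\circ h_{\cC,\theta}|\,dm .
$$
At the actual parameters $J_S$ vanishes. Thus $\Gamma_S\le2e$, and
\begin{equation}\label{e.J}
\E_\theta J_S(\theta)\le\bar\Gamma_S+2e\le\Delta_S+6e .
\end{equation}

It remains to remove the weights $\rho_\pm$. For $y\in V_a$ with $a\in\cC$, let $r_+(y)$ be the probability, given $Y'_0=y$, that one of $Y_1,\dots,Y_{N'}$ lies in $V_a$. Define $r_-(y)$ likewise from $Y_{-1},\dots,Y_{-N'}$, given $Y_0=y$. By \eqref{e.use} and \eqref{e.R},
$$
\int_{V_\cC}r_\pm\,dm\le N'Ls^d .
$$
Each of the $N'$ points lies in the support of at most one cell of $\cC$. So, conditionally on $a\in S$, the mean of $1-\rho_\pm(y)$ is at most $r_\pm(y)+N'\kappa$. For $y,y'\in V_a$ it follows that
$$
\E_S\big[\rho_-(y)\rho_+(y')\bigm|a\in S\big]\ge\tfrac12-r_-(y)-r_+(y').
$$
The functions $u_\pm$ do not depend on $S$ and are bounded by $1$. Averaging \eqref{e.J} over $S$ and using \eqref{e.Delta}, we obtain
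$$
\E_\theta\|u_--u_+\circ h_{\cC,\theta}\|_1\le CN'\big(n^2Ls^d+e\big).
$$
Here we used that $u_-=u_+\circ h_{\cC,\theta}$ outside $V_\cC$. By the triangle inequality, the same bound holds for $\E\|u_+\circ h_{\cC,\theta}-u_+\circ h_{\cC,\theta'}\|_1$.

Finally, put $\tilde w=w_0\circ(G_pf)^{-1}$. Then $u_+=\tilde w\circ F_\cC$, where $F_\cC$ is the inverse of an initial part of layer $p$. Lemma~\ref{l.osc}(d) bounds $\Osc_{\tau s}(\tilde w)$, and Lemma~\ref{l.osc}(a) gives \eqref{e.goal}.
\end{proof}

\subsection{The Chain Mixes before It Returns}

Put
$$
T=T_n=s_{p_0}^{-3}\le s_n^{-3\alpha}.
$$
For a path of any level, let $\Ret$ be the event that $\dist(X_t,X_{t'})\le\Lambda s_n$ for some $0\le t<t'\le T$.

\begin{prop}\label{p.mixing}
There is $\eps_n\to0$ such that, with high probability, every $f\in\cK$ satisfies:
\begin{enumerate}
\item[(a)] $\|P_{f,n}^T\psi\|_1\le\eps_n$ whenever $|\psi|\le1$ and $\int\psi\,dm=0$;
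\item[(b)] $\PP_{f,n}(\Ret)\le\eps_n$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume the conclusions of Propositions~\ref{p.uniform} and~\ref{p.test}.

(a) Define $p_{l+1}=\min(n,\lfloor(1+\gamma)p_l\rfloor)$, and let $k$ be the first index with $p_k=n$. This index is bounded independently of $n$.

Let $w_t=P_{f,n}^{T-t}\psi$. Then $w_t(X_t)$ is a martingale bounded by $1$, so the squared $L^2$ norms of its increments add up to at most $1$. Hence there is a time $t_0$ such that
$$
\E_{f,n}|w_{t+1}(X_{t+1})-w_t(X_t)|\le e:=C\sqrt{N'/T}\qquad\text{for }|t-t_0|\le kN'+1 .
$$
For these $t$, redraw the parameters of one class of layer $n$ in step $t$. The two resulting values of $w_{t+1}(X_{t+1})$ differ by at most $2e$ in the mean. Apply Lemma~\ref{l.osc}(d), with $F_\cC$ the part of the noise that follows the class, and average over that part. This gives $\Osc_{\tau s_n}(w_{t+1})\le Ce$. By Lemma~\ref{l.osc}(a,b), we also have $\|w_{t+1}\circ h\circ f-w_t\|_1\le Ce$.

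Now apply Proposition~\ref{p.test} to the pairs $(p_{k-1},p_k),\dots,(p_0,p_1)$ in turn, shortening the time interval by $N'$ at both ends each time. Since $s_{p_l}^dL_{p_{l+1}}\le s_{p_0}^{d-b(1+\gamma)}$, we get
$$
\Osc_{\tau s_{p_0}}(w_{t_0})\le n^C\big(s_{p_0}^{d-b(1+\gamma)}+T^{-1/2}\big).
$$
The function $w_{t_0}$ has mean zero. By Lemma~\ref{l.osc}(c),
$$
\|P_{f,n}^T\psi\|_1\le\|w_{t_0}\|_1\le n^C\big(s_{p_0}^{d-1-b(1+\gamma)}+s_{p_0}^{1/2}\big).
$$
This tends to $0$ by \eqref{e.exponents}.

(b) First let $f\in\cK_n$. Let $Q$ be the operator with kernel $\one_{\{\dist(x,y)\le\Lambda s_n\}}$, whose norm is at most $Cs_n^d$. For $t\ge2N+2$, \eqref{e.HS} gives
$$
\PP_{f,n}\big(\dist(X_0,X_t)\le\Lambda s_n\big)=\operatorname{Tr}(P_{f,n}^tQ)\le\|P_{f,n}^{N+1}\|_{\HS}^2\,\|Q\|\le CL_ns_n^d .
$$
For smaller $t$ the same bound is given by \eqref{e.R}. Together with Lemma~\ref{l.noise}(b), this shows that every $f\in\cK$ satisfies
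$$
\PP_{f,n}(\Ret)\le CT^2s_n^{d-b}+CTs_n^\gamma/\tau .
$$
This tends to $0$, because $6\alpha<1<d-b$ and $3\alpha<\gamma$.
\end{proof}

\section{Proof of the Main Results}\label{s.proof}

\subsection{Removing the Noise}

We use McDiarmid's inequality \cite{McD}. If $\Phi$ is a function of independent variables, and changing the $j$-th variable changes $\Phi$ by at most $c_j$, then
$$
\PP\big(|\Phi-\E\Phi|\ge\vartheta\big)\le2\exp\Big(-2\vartheta^2\Big/\sum c_j^2\Big).
$$

\begin{lemma}\label{l.chain}
Let $F$ be a measurable function of $(X_0,\dots,X_T)$ that is bounded by $1$ and vanishes on $\Ret$. With high probability,
$$
\sup_{f\in\cK}\big|\E_{f,n_\ell}F-\E_{f,n}F\big|\le Cs_n^\alpha .
$$
\end{lemma}

\begin{proof}
Fix $l<\ell$, and write $q=n_l$, $q'=n_{l+1}$, $s=s_q$. Condition on the layers of index less than $q$. Then $\Phi_f=\E_{f,q'}F$ is a function of the parameters of layer $q$.

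The mean of $\Phi_f$ is exactly $\E_{f,q}F$. Indeed, couple the paths of levels $q'$ and $q$ by Lemma~\ref{l.noise}(c). If they separate, then by \eqref{e.use} their common part already belongs to $\Ret$, and $F$ vanishes on both.

A stationary path uses a given cell of layer $q$ during $T$ steps with probability at most $CTs^d$. So changing one parameter changes $\Phi_f$ by at most $CTs^d$. There are at most $Cs^{-d}$ cells, and $T\le s^{-3\alpha}$. Therefore
$$
\PP\big(|\Phi_f-\E_{f,q}F|\ge s^\alpha\big)\le2\exp\big(-c\,s^{8\alpha-d}\big).
$$

Take an $s^{1+\gamma+5\alpha}$-dense subset of $\cK$ with at most $\exp(Cs^{-\beta(1+\gamma+5\alpha)})$ elements. By \eqref{e.exponents} we have $\beta(1+\gamma+5\alpha)<d-8\alpha$. So, outside an event of probability $\exp(-c\,s^{8\alpha-d})$, the deviation is less than $s^\alpha$ on this whole subset.

By Lemma~\ref{l.noise}(b), replacing $f\in\cK$ by a nearest element of the subset changes $\Phi_f$, and hence its mean, by at most $CTs^{1+\gamma+5\alpha}/(\tau s_{q'})\le s^\alpha$. Thus $|\E_{f,q'}F-\E_{f,q}F|\le3s^\alpha$ for all $f\in\cK$. Sum these bounds, and the failure probabilities, over $l$.
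\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.random}]
Let $h=h_n$ and $T=T_n$ be as above. We may assume that $|\phi|,|\psi|\le1$ and $\int\psi\,dm=0$. Put
$$
F_1=\one_{\Ret^c},\qquad F_2=\phi(X_0)\,\psi(X_T)\,\one_{\Ret^c}.
$$
By Proposition~\ref{p.mixing}, with high probability $\E_{f,n}F_1\ge1-\eps_n$ and $|\E_{f,n}F_2|\le2\eps_n$ for all $f\in\cK$. Lemma~\ref{l.chain}, applied to $F_1$ and $F_2$, then gives
$$
\sup_{f\in\cK}\big|\E_{f,n_\ell}[\phi(X_0)\psi(X_T)]\big|\le3\eps_n+Cs_n^\alpha .
$$
Each step of a path of level $n_\ell$ is within $s_{n_\ell}\le2^{-2^n}$ of the $K_1$-Lipschitz map $h\circ f$. Since $T\le2^{n/2}$,
$$
\dist\big(X_T,(h\circ f)^T(X_0)\big)\le K_1^T\,2^{-2^n}\longrightarrow0 .
$$
The uniform continuity of $\psi$ completes the proof.
\end{proof}

\subsection{Genericity}

Fix a dense sequence $(\phi_i)$ in $C(M)$. For an $m$-preserving homeomorphism $g$, let
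$$
c_k(g,T)=\max_{i,j\le k}\left|\int\phi_i\cdot\phi_j\circ g^T\,dm-\int\phi_i\,dm\int\phi_j\,dm\right| .
$$
Suppose that $c_k(g,T^{(k)})\to0$ for some integers $T^{(k)}\ge1$. Then the correlations of any two $L^2$ functions tend to zero along these times. So $g$ has no nonzero eigenfunction of mean zero; that is, $g$ is weakly mixing.

\begin{corol}\label{c.thin}
Let $\cK$ be a countable union of thin sets. For a generic $h\in\Diff^1_m(M)$, the map $h\circ f$ is weakly mixing for every $f\in\cK$.
\end{corol}

\begin{proof}
Finite unions of thin sets are thin, so $\cK$ is an increasing union of thin sets $\cK^{(k)}$. Let
$$
\cU_k=\Big\{h\in\Diff^1_m(M):\ \sup_{f\in\cK^{(k)}}c_k(h\circ f,T)<1/k\ \text{ for some }T\ge1\Big\}.
$$
This set is open, because the elements of $\cK^{(k)}$ are uniformly Lipschitz. Given $g\in\Diff^1_m(M)$, the set $g\circ\cK^{(k)}$ is thin. By Theorem~\ref{t.random}, $h_n\circ g\in\cU_k$ with high probability, so $\cU_k$ is dense. Every $h\in\bigcap_k\cU_k$ has the required property.
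\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Embed $M$ in some $\R^D$. By a theorem of Kolmogorov and Tikhomirov \cite{KT}, a bounded subset of $C^r(M,\R^D)$ is covered by $\exp(C\eps^{-d/r})$ balls of radius $\eps$ in the uniform norm. Let $r_k=d/(d-1)+1/k$, so that $d/r_k<d-1$. The maps $f\in\Diff^{r_k}_m(M)$ with $\|f\|_{C^{r_k}}\le k$ and $k$-Lipschitz inverse therefore form a thin set. The union of these sets contains $\Diff^r_m(M)$ for every $r>d/(d-1)$. Apply Corollary~\ref{c.thin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.family}]
Let $\cU_k\subset\cF(\cT)$ be the set of families such that $\sup_tc_k(f_t,T)<1/k$ for some $T\ge1$. It is open, since $\cT$ is compact.

For any family in $\cF(\cT)$, the maps $f_t$ are uniformly bi-Lipschitz, and $t\mapsto f_t$ is Lipschitz in the uniform metric. So $\{f_t:t\in\cT\}$ has polynomial covering numbers and is thin. By Theorem~\ref{t.random}, the family $(h_n\circ f_t)$ lies in $\cU_k$ with high probability, and it converges to $(f_t)$ in $\cF(\cT)$. Hence $\cU_k$ is dense. Every member of a family in $\bigcap_k\cU_k$ is weakly mixing.
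\end{proof}

\end{document}
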